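\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\VW}{\mathsf{VW}}\newcommand{\Ell}{\mathsf{Ell}}\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\pt}{\mathsf p}\newcommand{\ff}{\mathsf f}
\newcommand{\sH}{\mathsf H}\newcommand{\sS}{\mathsf S}\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\hX}{\widehat X}

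\begin{document}
\title{Elliptic Vafa--Witten invariants of the Enriques surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the elliptic genus refinement of the Vafa--Witten invariants of an Enriques surface, in every rank and for every divisibility. The constant term in the elliptic parameter is Oberdieck's conjectural $K$-theoretic formula, which is equivalent to the refined Klemm--Mari\~no formula for stable pairs. We also show that, among genera defined by odd power series, only the elliptic ones are independent of the polarization.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $Y$ be an Enriques surface and $p:X\to Y$ the total space of $K_Y$. For a Chern character $v=(r,\beta,n)$ put $v^2=\beta^2-2rn-r^2$. The refined Vafa--Witten invariant $\VW(v)$ of Thomas \cite{Th} and Liu \cite{Liu} is a $K$-theoretic count of semistable sheaves on $X$, and plays the role of a $\chi_y$-genus. Oberdieck computed its unrefined limit in \cite{Ob0}. In \cite{Ob} he conjectured a formula for $\VW(v)$ and proved it equivalent to a formula for the refined stable pair invariants of $X$.

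Here we pass from the $\chi_y$-genus to the elliptic genus. Let $t=e^\tau$ and
\[ \theta(y)=(e^{y/2}-e^{-y/2})\prod_{m\ge1}\frac{(1-e^yq^m)(1-e^{-y}q^m)}{(1-q^m)^2}. \]
The elliptic genus of a projective manifold $M$ with Chern roots $y_i$ is
\[ \Ell(M;\tau)=\int_M\prod_i \frac{y_i\,\theta(\tau-y_i)}{\theta(y_i)} . \]
We define $\VW^\theta(v)$ by integrating the class $\prod y/\theta(y)$ of the virtual tangent complex against the semistable classes of Kuhn--Liu--Thimm \cite{KLT}; see Section~\ref{sec:genus}. Its value at $q=0$ is $\VW(v)$. If $v$ is primitive and the polarization is generic, it is the virtual elliptic genus of the moduli space of stable sheaves on $Y$.

\begin{thm}\label{thm:main}
For every effective $v\in H^*(Y,\BZ)$ and every polarization,
\[ \VW^\theta(v)=2\sum_{\substack{k\mid v\\ k\ge1\ \mathrm{odd}}}\frac{\theta(\tau)}{k\,\theta(k\tau)}\,
\Ell\Big(\Hilb^{\frac{v^2}{2k^2}+\frac12}(Y);k\tau\Big). \]
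Terms with a negative or fractional number of points are zero.
\end{thm}

The right side is explicit. Write $\Ell(Y;\tau)=\sum c(m,l)q^mt^l=t^{-1}+10+t+O(q)$, which is the weak Jacobi form $\phi_{0,1}$. The formula of Dijkgraaf--Moore--Verlinde--Verlinde, proved in \cite{BL}, reads
\[ \sum_{n\ge0}\Ell(\Hilb^n(Y);\tau)\,Q^n=\prod_{n\ge1,\,m\ge0,\,l\in\BZ}(1-Q^nq^mt^l)^{-c(nm,l)}. \]

\subsection{Pandharipande--Thomas theory}
At $q=0$ the ratio $\theta(k\tau)/\theta(\tau)$ is the quantum integer $[k]_t$, and Theorem~\ref{thm:main} becomes Conjecture~1 of \cite{Ob}. So Theorem~1.3 of \cite{Ob} gives the following.

\begin{cor}
Conjectures 1 and 2 of \cite{Ob} hold. The $K$-theoretic stable pair invariants of $X$ satisfy
\[ \sum_{\beta,n}\mathsf{PT}_{n,\beta}(-p)^nQ^\beta=\exp\Big(\sum_{k\ \mathrm{odd}}\frac2k\sum_{\beta>0}\Omega_{\beta^2/2}(t^k,p^k)Q^{k\beta}\Big), \]
where
\[ \sum_d\Omega_d(t,p)q^d=\prod_{m\ge1}\frac1{(1-q^m)^8}\prod_{m\ \mathrm{odd}}
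\frac{1}{(1-q^m)^2\prod_\pm(1-t^{\pm1}q^m)\prod_{\pm,\pm}(1-t^{\pm1/2}p^{\pm1}q^m)}. \]
\end{cor}

We do not claim an elliptic version of the stable pair formula.

\subsection{Other genera}
The definition of $\VW^\theta$ makes sense for any odd power series $\theta=y+O(y^3)$. The next result says how far Theorem~\ref{thm:main} extends.

\begin{thm}\label{thm:genera}
Let $Y$ be unnodal and let $\theta=y+O(y^3)$ be odd.
\begin{enumerate}
\item[(i)] If $r$ is even, then $\VW^\theta(v)=0$ for every polarization.
\item[(ii)] The invariants $\VW^\theta(v)$ of primitive classes of rank $3$ are independent of the generic polarization if and only if $\theta(y)=e^{cy^2}\sigma(y)$ for a constant $c$ and a possibly degenerate Weierstrass function $\sigma$.
\end{enumerate}
\end{thm}

\subsection{Method and earlier work}
We work in Joyce's wall-crossing Lie algebra \cite{Joyce}, in the equivariant form of \cite{KLT}. The elliptic genus vanishes on brackets. Invariance of elliptic genera under flops goes back to Totaro \cite{Totaro}, and Liu \cite{LiuEll} studied it for wall-crossing. Virtual elliptic genera of moduli of sheaves appear in \cite{GK,FMR}. The $K$-theoretic multiple cover formula for K3 surfaces is due to Thomas \cite{ThK3}.

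In even rank we prove a parity property of the semistable classes. It is easy for primitive classes, and we reach the others by adding a line bundle, a device familiar from \cite{FT}.

In odd rank, Yoshioka's reflection method \cite{Yo} reduces the problem to the classes $(k,jf,n)$, where $f$ is a half-fiber. The main step computes one Fourier coefficient in $j$. We enlarge $X$ by a ruled surface over the half-fiber. Wall-crossing on the larger threefold shows that only chains of $k$ sheaves of rank one contribute, and these are evaluated on Hilbert schemes as in \cite{GT,La}. This step is a form of $\chi$-independence. It was suggested by Mellit's analysis of poles at roots of unity \cite{Mellit}, the Hecke operators of \cite{DHKSV} and Nekrasov's $qq$-characters \cite{Nek}, but uses none of their results.

\subsection{Plan of the paper}
Section~\ref{sec:back} sets up the formalism, and Section~\ref{sec:refl} concerns reflections. Sections~\ref{sec:even} and~\ref{sec:odd} treat even and odd rank. Theorem~\ref{thm:genera}(ii) is proved in Section~\ref{sec:other}.

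\section{Background}\label{sec:back}
\subsection{Conventions}
Cohomology is taken modulo torsion. The invariants are deformation invariant, by Theorem~\ref{thm:KLT}(b) below, so we take $Y$ unnodal. Then the ample cone is the positive cone and effective classes are nef. Write $H^2(Y,\BZ)=\BZ s\oplus\BZ f\oplus E_8(-1)$ with half-fibers $s,f$ and $s\cdot f=1$. Put $\sH=H^*(Y,\BQ)$ and $\pt=(0,0,1)$. The Euler form $\chi$ on $\sH$ is symmetric, and $v^2=-\chi(v,v)$.

For $r>0$ let $\Delta(v)=\beta^2/r-2n$. Slope semistable sheaves have $\Delta\ge0$. If $v=\sum v_i$ with $r_i>0$, then
\begin{equation}\label{eq:disc}
\Delta(v)=\sum\Delta(v_i)-\sum r_i\xi_i^2,\qquad \xi_i=\beta_i/r_i-\beta/r .
\end{equation}
Stability means Gieseker stability, possibly twisted by a $\BQ$-divisor. Since $K_Y$ is torsion, a Higgs field preserves the Harder--Narasimhan filtration. Hence a sheaf $F$ on $X$ is semistable if and only if $p_*F$ is.

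\subsection{Descendents}
Let $T=\BC^*$ scale the fibers of $X$, with tangent weight $t$. Until Section~\ref{sec:genus} we set $c_1(t)=1$. An equivariant family $F$ over a base with trivial action has $p_*F=\bigoplus_wE_wt^{-w}$, with Higgs field $E_w\to E_{w+1}\otimes K_Y$. We call the $E_w$ its \emph{layers}. Put
\[ E_w(x)=\sum_jE_{w,j}x^j,\qquad E(x)=\sum_we^{-wx}E_w(x)=\sum_jE_{(j)}x^j, \]
where $E_{w,j}\in\sH\otimes H^{2j}(\text{base})$ is the K\"unneth component of $\mathrm{ch}(E_w)$.

A \emph{descendent} is a polynomial in the coordinates of the $E_{(j)}$, $j\ge1$, where $E_{(j)}$ has degree $j$. A \emph{test function} is a descendent invariant under the translations $E(x)\mapsto e^{ux}E(x)$. Let $\fg_v$ be the dual of the space of test functions with $E(0)=v$. We extend scalars to $\BC$ when needed.

A \emph{component of type} $(v_w)$ is a functional, vanishing in high degree, on translation invariant polynomials in the layers $E_w(x)$ with $E_w(0)=v_w$. Types are finitely supported and taken up to shift. A component defines an element of $\fg_v$, where $v=\sum v_w$. A decomposition into components of distinct types is unique. Indeed, after fixing translations by a linear condition on $E_{(1)}$, distinct types give distinct points. Test functions can have any prescribed jets in the layers at these points, because the functions $x^je^{-wx}$ are linearly independent.

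\subsection{The bracket}
For $B=\sum b_jx^j$ with $b_0\in\BZ$ put
\[ e(B,u)=u^{b_0}\exp\Big(\sum_{j\ge1}(-1)^{j-1}(j-1)!\,b_ju^{-j}\Big). \]
This is the Euler class of a complex with Chern character $B$, twisted by the weight $u$. Write $\chi(F,E)$ for the series $\chi(F(-x),E(x))$. For functionals $a,b$ in the variables $E,F$ the Lie bracket is
\begin{equation}\label{eq:bracket}
[a,b](\alpha)=(a\otimes b)\Res_u\Big(K(u)\,\alpha(e^{ux}E+F)\Big),\qquad K(u)=\frac{e(B,u)^2}{e(B,u+1)e(B,u-1)} .
\end{equation}
Here $B=\chi(F,E)$, and $\Res_u$ is the coefficient of $u^{-1}$ at $u=\infty$. The kernel is the inverse Euler class of $-R\Hom_X(F,Ee^u)-R\Hom_X(Ee^u,F)$. It equals
\begin{equation}\label{eq:kernel}
K(u)=\exp\Big(-\sum_{m\ge1}\frac2{(2m)!}\,\partial_u^{2m}\log e(B,u)\Big).
\end{equation}
If $a,b$ are components, the integrand is rational in $u$ with poles at integers. The residue at $u=-j$ is a component obtained by shifting the layers of $a$ by $j$ and adding those of $b$. It vanishes unless some of these layers coincide in position or are adjacent.

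For Joyce--Song pairs, let $V$ be the Chern character of the framing bundle of $E$, for instance $H^0(E(N))$ with $N\gg0$. Then $a$ acts on functionals of all descendents by \eqref{eq:bracket} with the extra factor $e(V^\vee,1-u)/e(V,u)$. Let $\partial$ be evaluation at $E=0$.

\subsection{Semistable classes}
We use the following theorem for compactly supported sheaves on $X$, and on the threefold $\hX$ of Section~\ref{sec:hat}.

\begin{thm}[Kuhn--Liu--Thimm {\cite[\S1.3]{KLT}}]\label{thm:KLT}
Each stability condition determines classes $z_v$ with the following properties.
\begin{enumerate}
\item[(a)] If there are no strictly semistable sheaves, $z_v$ is integration over the virtual class, defined by localization.
\item[(b)] Fix a reduced Hilbert polynomial $P$ and let $z_P$ be the sum of the $z_v$ with this polynomial. For any framing functor, the sum of the virtual classes of the spaces of Joyce--Song pairs is $\exp(z_P)\partial$.
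\item[(c)] Consider the classes which have a given slope on a wall. The product of the $\exp(z_P)$ over these classes, in decreasing order of $P$, is the same on both sides of the wall.
\end{enumerate}
\end{thm}

The paper \cite{KLT} is written mainly in $K$-theory and also covers cohomology. The form above is obtained from the $K$-theoretic one by applying Riemann--Roch and dividing by $\widehat A(T^\vir)$.

Its hypotheses are Harder--Narasimhan filtrations, open and bounded semistability, finiteness of walls, a rank function, framing functors, and properness of the fixed loci of auxiliary framed moduli spaces. Sheaves of positive rank on $X$ are treated in \cite[\S7]{KLT}. The verification is the same in our other cases. The rank function is the leading coefficient of the Hilbert polynomial, and the framing functors are $H^0(F(N))$. A twist changes slopes by a bounded amount, so the usual boundedness theorems \cite[Ch.~3]{HL} apply. Finally, $T$-invariant pure sheaves of a given class lie on a fixed projective thickening of $Y$, or of $Y\cup\Sigma$ in the case of $\hX$. There the valuative criterion holds by Langton's argument, as in \cite[\S7]{Joyce}.

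\begin{lemma}\label{lem:types}
Let $r>0$. Then $z_v$ is a finite sum of components. In each of them the nonzero layers form an interval, and each $v_w$ is a sum of classes of semistable sheaves with the reduced Hilbert polynomial of $v$.
\end{lemma}
\begin{proof}
The fixed loci of Joyce--Song pairs have these properties, and the framed action preserves them. On test functions $z_v\partial=(-1)^{d-1}d\,z_v$, where $d=\rk V$. Now use (b) and induction on $r$.
\end{proof}

In the same way, $z_v=0$ unless there is a $T$-fixed semistable sheaf of class $v$.

\subsection{The elliptic genus}\label{sec:genus}
The virtual tangent complex has Chern character
\begin{equation}\label{eq:tvir}
\sum_j T_jx^j=(1-e^x)A(x),\qquad A=1-\chi(E,E).
\end{equation}
Since $\chi$ is symmetric, $A$ is an even series. For odd $\theta$ write $\log(y/\theta(y))=\sum\gamma_jy^j/j!$ and define
\[ \Phi=\exp\Big(\sum_j\gamma_j\tau^jT_j\Big),\qquad \varphi(a)=a(\Phi),\qquad \VW^\theta(v)=\varphi(z_v). \]
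Each coefficient of $\tau$ in $\Phi$ is a test function, invariant under isometries of $\sH$. For $\theta=e^{y/2}-e^{-y/2}$ this recovers the invariant $\VW(v)$ of \cite{Th,Liu}, by Riemann--Roch and \cite[\S7]{KLT}.

\begin{lemma}\label{lem:bracket}
If $\theta=e^{cy^2}\sigma(y)$, in particular for the theta function, then $\varphi([a,b])=0$. Hence $\VW^\theta(v)$ is independent of the stability condition and invariant under tensoring with line bundles.
\end{lemma}
\begin{proof}
Put $y=\tau u$ and $\kappa(y)=\theta(y+\tau)\theta(y-\tau)/\theta(y)^2$. Up to a factor independent of $u$, the product $K(u)\Phi(e^{ux}E+F)$ is
\begin{equation}\label{eq:ellkernel}
\Phi(E)\Phi(F)\exp\Big(-\sum_jb_j\tau^j\,\partial_y^j\log\kappa(y)\Big).
\end{equation}
We have $\log\kappa=-\sum_{m\ge1}2\tau^{2m}g^{(2m-2)}(y)/(2m)!$, where $g=-(\log\theta)''$ is $\wp$ plus a constant. So each coefficient of $\tau$ in the exponential is a polynomial in $\wp$ and $\wp'$. Such a function has residue zero at $y=0$. The rest follows from Theorem~\ref{thm:KLT}(c).
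\end{proof}

Unless stated otherwise, $\theta$ is the theta function from now on.

\section{Reflections of semistable sheaves}\label{sec:refl}
Let $\Psi$ be the autoequivalence
\[ \Psi(G)=\mathrm{Cone}\big(R\Hom(\CO,G)\otimes\CO\oplus R\Hom(K_Y,G)\otimes K_Y\to G\big). \]
It descends from the spherical twist by $\CO_S$ on the K3 cover $S$. It therefore lifts $T$-equivariantly to $X=(S\times\BC)/\BZ_2$, compatibly with $p_*$.

Suppose that $\Psi$, or a shift of it, identifies the categories of semistable sheaves of classes $jw$ and $jw'$ for $j\le k$, for generic polarizations. Then it identifies the Higgs sheaves, their obstruction theories and their framing functors. By Theorem~\ref{thm:KLT}(b), for any odd $\theta$,
\begin{equation}\label{eq:transport}
\VW^\theta(kw)=\VW^\theta(kw').
\end{equation}

In this section we write $(r,\beta,n)=\langle r,\beta,\rho\rangle$ with $\rho=-2n-r$. The square is $\beta^2+r\rho$, the Euler characteristic is $(r-\rho)/2$, and $\Psi$ exchanges $r$ and $\rho$. Tensoring with $\CO(D)$ gives $\langle r,\beta+rD,\rho-2\beta D-rD^2\rangle$. The next lemma is a covariant variant of \cite[\S4]{Yo}.

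\begin{lemma}\label{lem:refl}
Fix $k$, $r>0$, the square $w^2$ and an integer $b\ne0$. Let $w=\langle r,\beta,\rho\rangle$ be primitive, with the divisibility of $\beta$ dividing $b$. If $\rho\gg0$, then \eqref{eq:transport} holds for $w'=\langle\rho,\beta,r\rangle$.
\end{lemma}
\begin{proof}
The primitive part of $\beta$ has very negative square, so $\beta^\perp$ is not a wall for any $jw$ with $j\le k$. Choose $H$ ample and generic in $\beta^\perp$, and $H'$ generic and close to $H$ with $\beta\cdot H'>0$. Let $\CP$ be the category of $\mu_H$-semistable torsion-free sheaves of degree zero, and put $\mathcal W=\CO\oplus K_Y$.

Let $E\in\CP$ have class $jw$. Its Jordan--H\"older factors have $c_1/\rk=\beta/r$. So $E$ and its subquotients in $\CP$ have no maps to or from $\mathcal W$. For any such sheaf, $E^+=\Psi^{-1}E$ is the universal extension of $E$ by $a=-\chi(E)$ copies of $\mathcal W$. It lies in $\CP$ and has rank $\rho(E)$.

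First let $G$ be $H'$-semistable of class $jw'$. Then $G\in\CP$ and $\Hom(G,\mathcal W)=0$. The sheaves $\CO,K_Y$ are stable and locally free, and $\Ext^1(\mathcal W,\mathcal W)=0$. Hence the evaluation map $H^0(G)\otimes\CO\oplus\Hom(K_Y,G)\otimes K_Y\to G$ is injective with cokernel in $\CP$. The cokernel has class $\langle jr-m,j\beta,j\rho+m\rangle$, where $m=\dim\Ext^1(\mathcal W,G)$. Bogomolov's inequality reads
\[ j^2w^2-mj(\rho-r)-m^2\ge-(jr-m)^2 . \]
For $\rho\gg0$ it forces $m=0$. Thus $G=E^+$ with $E\in\CP$ of class $jw$.

It remains to show that $E$ is semistable if and only if $E^+$ is $H'$-semistable. If a saturated $E_1\subset E$ destabilizes, then $\rho(E_1)/\rk E_1<\rho/r$, and $E_1^+\subset E^+$ has larger $H'$-slope.

Conversely, let $E$ be semistable. As $H'$ is close to $H$, it suffices to test saturated subsheaves $G_1\subset E^+$ in $\CP$. The kernel of $G_1\to E$ is a direct summand of $\mathcal W^a$. Let $E_1$ be the saturation of the image. The pushout of the universal extension to the complementary summand splits over the image, hence over $E_1$. Its extension classes therefore come from $\Ext^1(E/E_1,\mathcal W)$, so the complementary summand has rank at most $-2\chi(E/E_1)$. This gives
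\[ \rk G_1\ge\rho(E_1)\ge(\rk E_1)\rho/r . \]
Since $c_1(G_1)=(\rk E_1)\beta/r$, the $H'$-slope of $G_1$ is at most that of $E^+$. In case of equality, $G_1$ has class $(\rk E_1/r)w'-l\pt$ with $l\ge0$. So $G_1$ does not destabilize.
\end{proof}

\begin{prop}\label{prop:refl}
If $w$ is primitive of odd rank, then $\VW^\theta(kw)=\VW^\theta(k,0,-km)$, where $m=(w^2+1)/2$.
\end{prop}
\begin{proof}
Let $w=\langle r,\beta,\rho\rangle$. Both $r$ and $\rho$ are odd, and after a twist $\beta\neq0$. The vectors $f+\delta-\frac12\delta^2s$ with $\delta\in E_8(-1)$ are primitive isotropic. Their product with $\beta$ is not identically zero modulo any prime not dividing $\beta$. So after changing the splitting of $H^2(Y,\BZ)$ we may assume that $b=\beta\cdot f$ is nonzero and $\gcd(r,\rho,b)=1$.

Twisting by $\delta\in E_8(-1)$ keeps $b$ and replaces $\rho$ by $\rho-2\beta\delta-r\delta^2$. This function of $\delta$ is nonzero modulo every prime dividing $b$. So we can arrange $\gcd(\rho,b)=1$ and $\rho\gg0$. Lemma~\ref{lem:refl} then passes to $\langle\rho,\beta,r\rangle$.

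Next twist by $\delta+cf$. The last coordinate becomes $r-2\beta\delta-\rho\delta^2-2cb$. We can make it $1$ if $\beta\delta+\rho\delta^2/2\equiv(r-1)/2 \pmod b$. This is solvable by completing the square, since $E_8$ represents every positive even integer. We reach $\langle\rho,\beta',1\rangle$ with $\beta'\cdot f=b$. Apply Lemma~\ref{lem:refl} to $\langle1,\beta',\rho\rangle$ and twist by $-\beta'$.
\end{proof}

\section{Even rank}\label{sec:even}
Call $a\in\fg_v$ \emph{balanced} if it vanishes on test functions of degree $\not\equiv v^2+1\pmod 2$. Every element is the sum of a balanced and an unbalanced part. By \eqref{eq:kernel}, the homogeneous parts of $K$ have degrees $0,-2,-4,\dots$. Hence bracketing with a balanced element preserves this decomposition.

If $v$ is primitive and stability is generic, the $T$-fixed locus is the moduli space $M$ of stable sheaves on $Y$. It has virtual dimension $v^2+1$, and
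\[ z_v(\alpha)=\int_{[M]^\vir}\alpha\cdot c\big((T_M^\vir)^\vee\big). \]
The odd Chern classes vanish because $A$ is even. So $z_v$ is balanced in this case.

\begin{lemma}\label{lem:inj}
Let $0\ne\delta\in\fg_v$. If $r>0$, let $L$ be the class of a line bundle. If $r=0$, let $L=(0,e,0)$ for a half-fiber $e$. If $|\chi(v,L)|$ is sufficiently large, then $[z_L,\delta]\ne0$.
\end{lemma}
\begin{proof}
In the first case the moduli space of $L$ is two points, with $F(x)=L$. In the second it is two elliptic curves, with $F(x)=L-\omega x\,\pt$, where $\omega$ is the point class. Let $\epsilon\in\{0,1\}$ be its dimension, and let $d$ be the lowest degree in which $\delta\neq0$. For $\alpha$ of degree $d+1+\epsilon$, only the degree $-2$ part of $K$ contributes. Thus $[z_L,\delta](\alpha)=2\delta(S\alpha)$ with
\[ S\alpha=\int\Res_u\Big(\sum_{j\ge0}(-1)^j(j+1)!\,b_ju^{-j-2}\Big)\alpha(E+e^{ux}F),\qquad B=\chi(E,F), \]
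where the integral is over one component.

Choose $\eta\perp L$ with $\chi(\eta,v)\neq0$; in the second case take $\eta=L$. Restriction to the slice $\chi(\eta,E_{(1)})=0$ identifies the test functions for $v$ and for $v+L$ with the same polynomial ring. Adding $e^{ux}F$ preserves the slice. In these terms $S=\chi(v,L)S_0+S_1$, where $S_0,S_1$ do not involve $v$.

The operator $S_0$ comes from $j=0$. It is a nonzero homogeneous differential operator with constant coefficients, so it maps degree $d+1+\epsilon$ onto degree $d$. By Witt's theorem over $\BC$, there are only finitely many pairs $(S_0,S_1)$ up to isomorphism as $L$ varies. Hence $S$ is onto except for finitely many values of $\chi(v,L)$.
\end{proof}

\begin{prop}\label{prop:parity}
If $(r,\beta)\neq(0,0)$, then $z_v$ is balanced for every stability condition.
\end{prop}
\begin{proof}
\emph{Positive rank.} Take a counterexample with $r$ minimal and then $\Delta(v)$ minimal. Let $\delta\neq0$ be the unbalanced part of $z_v$. It does not depend on stability, because the wall-crossing terms are brackets of classes of lower rank.

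Let $d$ be the denominator of $\beta/r$. Choose a line bundle $L$ such that $\xi=c_1(L)-\beta/r$ has very negative square and $d\xi$ is primitive. Then $v+L$ is primitive. Cross the wall $\xi^\perp$ for $v+L$ at a generic point. The class $z_{v+L}$ is balanced on both sides. Brackets of classes of rank less than $r$ are balanced, so we need only examine decompositions $v'+L'$ of ranks $r$ and $1$.

For these $c_1(L')-\beta/r=\lambda\xi$ with $\lambda\in1+d\BZ$. The difference of the two values of $c_1/\rk$ is $((r+1)\lambda-1)\xi/r$. As $\xi^2\ll0$, formula \eqref{eq:disc} and Bogomolov's inequality force $\lambda\in\{0,1\}$. If $\lambda=0$, then $d=1$ and $v'$ is primitive. If $\lambda=1$, then $v'=v+a\pt$ with $a\ge0$, and $z_{v'}$ is balanced for $a>0$ by minimality. The unbalanced part of the wall-crossing formula is therefore $[z_L,\delta]=0$. This contradicts Lemma~\ref{lem:inj}.

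\emph{Rank zero.} Fix $H$, allow all twists, and take a counterexample $v=kw$ of minimal degree, with $w$ primitive. Again $\delta$ does not depend on the twist. Choose a half-fiber $e$ such that $\beta\cdot e\gg0$ and the primitive part of $\beta$ spans a saturated lattice with $e$. For this, take a splitting with $\beta\cdot s>0$ and use $e=f+\gamma-\frac12\gamma^2s$ for a suitable large $\gamma\in E_8(-1)$. With $L=(0,e,0)$, the lattice $\BZ w+\BZ L$ is then saturated.

Cross the wall where $v$ and $L$ have equal twisted slope, at a generic twist. The summands of $v+L$ are classes $xw+yL$ with $x,y\in\BZ$. Their curve classes are nef, which gives $0\le x\le k$ and, as $\beta\cdot e\gg0$, also $y\in\{0,1\}$. The summands with $y=1$ are primitive. Those with $y=0$ and $x<k$ are balanced by minimality. Again $[z_L,\delta]=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genera}(i)]
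By \eqref{eq:tvir}, $\Phi$ involves only test functions of even degree. If $r$ is even, so is $v^2$, and a balanced class kills $\Phi$. This leaves $v=(0,0,n)$.

The sheaves $E_y=\Psi(\CO_y)[-1]=\ker(\CO\oplus K_Y\to\CO_y)$ are stable of isotropic class $(2,0,-1)$, and $E_y\otimes K_Y\cong E_y$. Any other stable sheaf of proportional class would be orthogonal to all $E_y$, hence zero. So for generic $H$ the functor $\Psi[-1]$ identifies zero-dimensional sheaves with semistable sheaves of class a multiple of $(2,0,-1)$. Now apply \eqref{eq:transport}.
\end{proof}

\section{Odd rank}\label{sec:odd}
Fix an odd integer $k>1$ and $m\ge0$. Put $\zeta=e^{2\pi i/k}$ and $v_0=(k,0,-km)$. This section proves the following.

\begin{prop}\label{prop:fourier}
\[ \sum_{j=0}^{k-1}\zeta^j\,\VW^\theta(k,jf,-km)=\frac{2\,\theta(\tau)}{k\,\theta(k\tau)}\,\Ell(\Hilb^m(Y);k\tau). \]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:fourier}]
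In even rank both sides vanish. In odd rank we use induction on the divisibility $k$. By Proposition~\ref{prop:refl} we may take $v=(k,0,-km)$, and both sides vanish if $m<0$. For $k=1$ the moduli space is two copies of $\Hilb^m(Y)$.

Let $k>1$. The class $(k,jf,-km)$ has square $v^2$ and divisibility $\gcd(j,k)$, so the theorem holds for it when $0<j<k$. The claimed formula satisfies Proposition~\ref{prop:fourier}, since for $d\mid k$ the sum of $\zeta^j$ over the multiples $j$ of $d$ vanishes unless $d=k$. Hence it also holds for $j=0$.
\end{proof}

\subsection{Classes of fiber degree zero}
Let $\Gamma=\{(r,\beta,n):\beta\cdot f=0\}$ and $\ff=(0,f,0)$. We write $\bar v$ for the image of $v$ in $\Gamma/\BZ\ff$. The classes with $r>0$ and $\Delta\ge0$, together with the $-a\pt$ for $a\ge0$, form a monoid in $\Gamma/\BZ\ff$. Let $\sS$ be the set of summands of $\bar v_0$ in this monoid. It is finite by \eqref{eq:disc}, because $f^\perp/f$ is negative definite. We work modulo the ideal of classes outside $\sS$.

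Take $H=s+Nf+\varepsilon$ with $\varepsilon\in E_8(-1)_\BQ$ small and generic. Then $H\cdot f=1$, and two rank one classes over $\sS$ with the same slope have the same $c_1$. We fix $N$ large enough for the next lemma.

\begin{lemma}\label{lem:suitable}
Let $N\gg0$. Let $E$ be torsion-free with class in $\Gamma$, of rank at most $k$ and with $\Delta(E)\le\Delta(v_0)$. Suppose $E$ has a filtration with slope semistable factors whose slopes differ by at most $k$. Then the classes of the factors lie in $\Gamma$.
\end{lemma}
\begin{proof}
In \eqref{eq:disc} we have $|\xi_i\cdot H|\le k$, so the Hodge index theorem bounds $\xi_i^2$ from above. Bogomolov's inequality then bounds it from below, independently of $N$. The projection of $f$ to $H^\perp$ has square $-1/H^2$. Cauchy--Schwarz gives $\xi_i\cdot f=O(N^{-1/2})$. This number lies in $\frac1{r_i}\BZ$, so it is zero.
\end{proof}

In particular, for $\bar v\in\sS$ all layers of $z_v$ lie in $\Gamma$. From now on $\fg$ denotes the Lie algebra spanned by the components whose nonzero layers form an interval, have positive rank and lie in $\Gamma$.

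Let $\sT$ multiply all layers by $e^f$. It raises slopes by one. Fix an irrational number $\mu$, and let $U\in\exp(\fg)$ be the ordered product of the $\exp(z_P)$ with slope in $(\mu-1,\mu)$. By Lemma~\ref{lem:bracket}, $\varphi(\log U)$ contains each $\VW^\theta(k,jf,-km)$, for $j$ modulo $k$, exactly once.

\subsection{An auxiliary threefold}\label{sec:hat}
Let $C\subset Y$ be a half-fiber of class $f$, a smooth elliptic curve. In $\mathbb P(K_Y\oplus\CO)$ let $\Sigma$ be the ruled surface over $C$. Blow up the curve where $\Sigma$ meets the divisor at infinity. Then blow up the intersection of the proper transform of $\Sigma$ with the exceptional divisor. Remove the proper transforms of the divisor at infinity and of the first exceptional divisor.

This gives a quasi-projective threefold $\hX=X\cup\mathbb B$ over $Y$, where $\mathbb B$ is a line bundle over $C$. Let $y$ be a local equation of $C$ and $w$ the inverse fiber coordinate. The new chart has coordinates $y'=y/w^2$ and $w$, with $\mathbb B=\{w=0\}$. Since $dy\wedge dw/w^2=dy'\wedge dw$, the Calabi--Yau form extends to $\hX$ without zeros. The only compact $T$-invariant irreducible surfaces are $Y$ and $\Sigma$.

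Let $\ell$ be the class of $\CO_\Sigma$. Polarize $\hX$ by $H+\epsilon\mathbb B$ with $\epsilon>0$ small, and twist stability by $b\,\mathbb B$. Varying $b$ does not affect sheaves supported in $X$, and moves the slope of a class $v+\ell$ through all values. The support of a pure sheaf $F$ of class $v+\ell$ meets $\mathbb B$ in a single reduced curve. So for each saturated subsheaf, either it or its quotient is supported in $X$.

For irrational $\nu$, let $N_\nu(v)$ be the moduli space of such $F$ for which
\begin{itemize}
\item all nonzero subsheaves supported in $X$ have slope $<\nu$, and
\item all pure two-dimensional quotients supported in $X$ have slope $>\nu$.
\end{itemize}
This is the space of semistable sheaves when the twisted slope of $F$ is close to $\nu$, and all of them are stable. Tensoring with $\CO(\mathbb B)$ gives $N_\nu(v)\cong N_\nu(v+\ff)$ and does not change $F|_X$.

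\begin{lemma}\label{lem:hat}
Let $F=F_1\oplus\dots\oplus F_l$ be $T$-equivariant and slope semistable of class $v+\ell$, with $\bar v\in\sS$ and $F_2,\dots,F_l$ supported in $X$. Then $F_1$ has class $v_1+\ell$ with $\bar v_1\in\sS$, the classes of the other $F_i$ lie over $\sS$, and all layers of $F|_X$ have class in $\Gamma$.
\end{lemma}
\begin{proof}
Let $E\subset F$ be the maximal subsheaf supported on $Y$. Then $G=F/E$ is torsion-free of rank one on $\Sigma$. Its degree along $C$ is $\chi(F|^L_Y)=0$. So $G$ has class $\ell+j\ff-a\pt$ with $a\ge0$, and $E$ has class $v-j\ff+a\pt$.

Let $\nu$ be the slope of $F$. Let $E'$ be the quotient of $F$ by its maximal subsheaf supported on $\Sigma$, so that $\mu(E')\ge\nu$. The sheaf $E'/E$ is a quotient of $G$ supported on the $r$-th thickening of $Y$. Hence $\mu(E)\ge\mu(E')-1\ge\nu-1$. All Harder--Narasimhan slopes of $E$ are at most $\nu$, so they lie in $[\nu-r,\nu]$.

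Apply Lemma~\ref{lem:suitable} to $p_*E$, refining its Harder--Narasimhan filtration by the layers and by the summands $F_i$. The nonzero layers of $G|_X$ have class $\ff$ minus a multiple of $\pt$. All claims follow.
\end{proof}

To $F$ we attach the descendents of its derived restriction to $Y$. This restriction has Chern character
\[ D(x)=\sum_we^{-wx}D_w(x),\qquad D_w=E_w-E_{w-1},\qquad D(0)=\ff, \]
where the $E_w$ are the layers of $F|_X$. Only finitely many $D_w$ are nonzero. Let $\fm$ be the space of sums of components in the variables $D_w$, with $D_w(0)\in\Gamma$, labelled by $\bar v\in\sS$.

For a family $E$ supported on $Y$, the complex $R\Hom_{\hX}(F,E)$ has Chern character $B=\chi(D,E)$, of rank zero. By Serre duality, the bracket on $\hX$ induces the following action of $\fg$ on $\fm$:
\begin{equation}\label{eq:action}
(a\cdot\Lambda)(\alpha)=(a\otimes\Lambda)\Res_u\Big(\frac{e(B,u)}{e(B,u-1)}\,\alpha\big(D+(1-e^{-x})e^{ux}E\big)\Big).
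\end{equation}
Let $\Lambda_\nu\in\fm$ be the sum over $\bar v\in\sS$ of the virtual classes of the $N_\nu(v)$. The term $\bar v=0$ is special. Here $N_\nu(0)=\mathrm{Pic}^0(\Sigma)$ is an elliptic curve with obstruction bundle $t$. Its class $\lambda$ is integration over this curve, with a single layer
\[ D_0=\mathsf P(x)=\ff-\omega x\,\pt . \]

\begin{prop}\label{prop:periodic}
The element $\Lambda=\Lambda_{\mu-1}$ satisfies $\sT\Lambda=U\Lambda$.
\end{prop}
\begin{proof}
Tensoring with the pullback of $\CO_Y(C)$ gives $\sT\Lambda_{\mu-1}=\Lambda_\mu$. Now move $\nu$ from $\mu-1$ to $\mu$ by varying $b$. By Lemma~\ref{lem:hat}, only classes over $\sS$ contribute to the walls. Consider the part of Theorem~\ref{thm:KLT}(c) linear in $\ell$. It says that crossing $\nu$ multiplies $\Lambda_\nu$ by the ordered product of the $\exp(z_P)$ of slope $\nu$. So $\Lambda_\mu=U\Lambda_{\mu-1}$.
\end{proof}

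\subsection{A normal form}
A \emph{shape} is a type taken modulo $\ff$ in every layer. Let $n_w=c_1(E_w)\cdot s$ be the coefficient of $\ff$ in $E_w(0)$, and regard it now as a polynomial variable of degree zero. A component of a given shape is a functional, vanishing in high degree, on translation invariant polynomials in the layers, including these variables.

Since $\chi(\ff,\Gamma)=0$, the exponents $b_0$ in \eqref{eq:bracket} and \eqref{eq:action} do not depend on the $n_w$, layer by layer. Both formulas are therefore polynomial in the $n_w$. They define a Lie algebra $\widetilde\fg$ and a module $\widetilde\fm$ spanned by components of shapes, and Lemma~\ref{lem:bracket} holds for $\widetilde\fg$.

In $\widetilde\fm$ we make two conventions. Each component involves a finite window of layers, outside which $D_w=0$. Also, instead of identifying a component with its shift $w\mapsto w+1$, we declare the shift to be $\zeta$ times the component.

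Map $\fg\to\widetilde\fg$ and $\fm\to\widetilde\fm$ by multiplying each component by
\[ \zeta^{\sum_w n_w}\qquad\text{and}\qquad \zeta^{-\sum_ww\,c_1(D_w)\cdot s}, \]
respectively. The second map is well defined because $\sum D_w(0)=\ff$. The maps respect the bracket and the action. They carry $\sT$ to the automorphism $\sigma$ which is $\zeta^r\sT$ in rank $r$. We keep the names $U,\Lambda$ for the images, so that $\sigma\Lambda=U\Lambda$.

The operator $\sT$ is locally unipotent on polynomials. Hence $\sigma-1$ is invertible in ranks $0<r<k$. For $h\in\exp(\widetilde\fg)$, replacing $(U,\Lambda)$ by $(\sigma(h)Uh^{-1},h\Lambda)$ preserves the equation $\sigma\Lambda=U\Lambda$. If $h=\exp(b)$ with $b$ of rank $r$, this changes the rank $r$ part of $\log U$ by $(\sigma-1)b$ and leaves lower ranks alone. So we can remove the ranks $1,\dots,k-1$ in turn. Then $U$ becomes $\exp(R)$ with $R$ of rank $k$.

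The rank zero part $\Lambda^0$ of $\Lambda$ has not changed. If $\Lambda^k$ is the new rank $k$ part, then
\begin{equation}\label{eq:normal}
\sigma\Lambda^0=\Lambda^0,\qquad R\cdot\Lambda^0=(\sigma-1)\Lambda^k .
\end{equation}
In rank $k$ we have $\sigma=\sT$, and $\varphi$ kills brackets and the image of $\sT-1$. Therefore
\begin{equation}\label{eq:phiR}
\varphi(R_{\bar v_0})=\sum_{j=0}^{k-1}\zeta^j\,\VW^\theta(k,jf,-km).
\end{equation}
Call a component \emph{thin} if all its layers have rank at most one.

\begin{prop}\label{prop:thick}
Every component of $R$ which is not thin lies in the image of $\sT-1$, and so is killed by $\varphi$.
\end{prop}
\begin{proof}
Let the ranks of the layers be $r_w\ge1$ for $w$ in an interval $I$. Then $\sum r_w=k$ and $|I|<k$. We first claim that
\begin{equation}\label{eq:roots}
\textstyle\sum_{w\in I}r_w\zeta^{-w}\neq0 .
\end{equation}
Otherwise $\sum_{w\in I}(r_w-1)\zeta^{-w}$ equals the sum of the $k$-th roots of unity on the complementary arc. Both sums have $k-|I|$ terms. Rotate so that the complementary arc is centered at $1$. Each of its roots then has larger real part than each root from $I$, a contradiction.

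Fix $(r_w)$ and use induction on $\Delta(\bar v)$. The element $\Lambda^0$ is $\lambda$ plus $\sT$-invariant terms with labels $-a\pt$, $a>0$. In label $\bar v$ these terms are multiplied by $R_{\bar v+a\pt}$, to which the induction hypothesis applies. So if $R'$ is a component of $R_{\bar v}$ with ranks $(r_w)$, then \eqref{eq:normal} shows that $R'\cdot\lambda$ lies in the image of $\sT-1$.

Let $\alpha$ be a translation invariant polynomial in the layers $E_w$, $w\in I$. We view it as a function of the $D_w$ through $E_w=\sum_{i\le w}D_i$. By \eqref{eq:action} we have $(R'\cdot\lambda)(\alpha)=\pm R'(S\alpha)$, where
\[ S\alpha=\sum_j\zeta^{-j}\int_{\mathrm{Pic}^0(\Sigma)}\Res_{u=0}\;\prod_{w\in I}\frac{e\big(\chi(\mathsf P,E_w),\,j-w-u\big)}{e\big(\chi(\mathsf P,E_w),\,j-w-1-u\big)}\;
\alpha\big(E_w+1_{w\ge j}\,e^{ux}\mathsf P\big). \]
The sum is finite, since only the factors with $w=j$ or $w=j-1$ have poles. The operator $S$ does not lower degrees and preserves translation invariance. It commutes with $\sT$, because $e^f\mathsf P=\mathsf P$. We work modulo a degree beyond which $R'$ vanishes.

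Split $\sH$ as $\BQ s\oplus\BQ f\oplus\langle s,f\rangle^\perp$. Give weight $1$ to the coordinates along $s$, weight $-1$ to those along $f$, and weight $0$ to the rest. The variables of weight $1$ have positive degree, so weights are bounded above.

Every occurrence of the summand $\ff$ of $\mathsf P$ raises the weight. In the kernel it multiplies by an $s$-coordinate, and in $\alpha$ it removes an $f$-coordinate. So the weight-preserving part of $S$ is found by replacing $\mathsf P$ with $-\omega x\,\pt$. The kernel is then $1+\omega(\cdots)$, and $\alpha$ changes by $\omega$ times a polynomial in $u$. Only the simple pole of the kernel contributes, and its residue is $\pm\omega(r_j-r_{j-1})$. Thus the weight-preserving part is the scalar
\[ \pm\sum_j\zeta^{-j}(r_j-r_{j-1})=\pm(1-\zeta^{-1})\sum_wr_w\zeta^{-w}, \]
which is nonzero by \eqref{eq:roots}.

So $S$ is a nonzero scalar plus a locally nilpotent operator. It is therefore bijective on the $\sT$-invariant polynomials. For these $R'(S\alpha)=0$. Hence $R'$ kills all $\sT$-invariant polynomials, which means that it lies in the image of $\sT-1$.
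\end{proof}

\subsection{Thin components}
The components which are not thin span an ideal, and we now work modulo this ideal. For thin $a,b$, let $a*b$ be the term of $[b,a]$ in which the layers of $b$ directly follow those of $a$. Then $[b,a]=a*b-b*a$.

The only singular factor in $a*b$ is $1/e(\chi(F',E'),y)$, where $F'$ is the last layer of $a$, $E'$ is the first layer of $b$, and $y$ is the local coordinate at the pole. In an iterated product each link has its own variable $y$. Hence $*$ is associative.

For $u\in\Gamma$ of rank one, write $z_u=2h_u$. Here $h_u$ is the contribution of one of the two copies of $\Hilb^{\Delta(u)/2}(Y)$.

\begin{lemma}\label{lem:thin}
\begin{enumerate}
\item[(i)] The value $\varphi(h_{u_1}*\dots*h_{u_l})$ is zero unless all $\bar u_i$ are equal. If they are, and $\Delta(u_i)=2d$, it is
\[ (-1)^{l-1}\frac{\theta(\tau)}{\theta(l\tau)}\,\Ell(\Hilb^d(Y);l\tau). \]
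\item[(ii)] Let $\bar v\in\sS$. The thin part of $z_v$ is $\frac2l\,h_u^{*l}$ if $v=lu$ with $l$ odd and $u$ of rank one. Otherwise it is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose $\gamma=c_1(u_{i+1})-c_1(u_i)$ is not a multiple of $f$. Then $\gamma^2<0$, so neither $\gamma$ nor $-\gamma$ is effective. The complex $R\Hom(E_i,E_{i+1})[1]$ is then a vector bundle, and the link has no pole.

So let all differences be multiples of $f$. The number in question is an integral over $\prod\Hilb^{d_i}(Y)$ of a universal expression in the Chern classes of the complexes $R\Hom(I_i,I_j\otimes L_{ij})$. It depends on the $L_{ij}$ only through their intersection numbers with each other and with $K_Y$; see \cite{EGL} and \cite[\S7]{La}. These are zero, so we may take all $L_{ij}$ trivial. Then
\[ \Res_y\frac{y^a}{e(\chi(I_i,I_{i+1}),y)}=c_{d_i+d_{i+1}+a}\big({-R\Hom}(I_i,I_{i+1})\big). \]
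For $a>0$ this class vanishes \cite{CO}. For $a=0$ it is the virtual class of the nested Hilbert scheme $\{I_i\subset I_{i+1}\}$ by \cite{GT}. So it is the diagonal if $d_i=d_{i+1}$, and zero if $d_i<d_{i+1}$. It is also zero if $d_i>d_{i+1}$, because Serre duality exchanges the two factors up to torsion.

We are left with an integral over the diagonal $M=\Hilb^d(Y)$. With $W=1+t+\dots+t^{l-1}$, formula \eqref{eq:tvir} gives
\[ T^\vir=1-t+(T_M-1)(W^\vee-tW). \]
Since $T_M$ has even rank and is rationally self-dual, the contributions of $T_Mt^{-j}$ and $-T_Mt^j$ cancel for $0<j<l$. The terms $T_M-T_Mt^l$ give $\Ell(M;l\tau)$. The remaining terms give
\[ \prod_{j=1}^{l-1}\theta(-j\tau)\Big/\prod_{j=2}^{l}\theta(j\tau)=(-1)^{l-1}\theta(\tau)/\theta(l\tau). \]

(ii) By Lemma~\ref{lem:types} and the choice of $H$, all layers of a thin component of $z_v$ have the same class $u$. In a thin fixed Joyce--Song pair, the Higgs field maps each layer isomorphically to the next. The fixed locus is therefore the projective bundle $\mathbb P(V_0)$ of sections of the first layer, over the two copies of the Hilbert scheme. It is smooth of the expected dimension.

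By the proof of (i), $h_u^{*a}$ is supported on the diagonal. On it the framing factor telescopes to $\pm e(V_0,y-a)/e(V_0,y)$, where $y$ is the residue variable. So the fixed locus above contributes $2h_u^{*l}\partial$.

Now let $h_u^{*a}$ act on $h_u^{*b}\partial$ with $b>0$. Placing the new layers after the old ones gives $h_u^{*(a+b)}\partial$. Placing them before gives zero. Indeed, the framing factor then contributes the Euler class of $V_0\otimes\CO(1)$ on $\mathbb P(V_0)$, and this bundle has a nowhere vanishing section.

By Theorem~\ref{thm:KLT}(b) and induction on $l$, the thin part of $z_{lu}$ is $c_lh_u^{*l}$, where
\[ \exp\Big(\sum_lc_ly^l\Big)=1+2y+2y^2+\dots=\frac{1+y}{1-y}. \]
So $c_l=2/l$ for odd $l$, and $c_l=0$ for even $l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fourier}]
By \eqref{eq:phiR} and Proposition~\ref{prop:thick}, we must evaluate $\varphi$ on the thin part of $R_{\bar v_0}$. Let $\mathfrak a$ be the span of the products of the $h_u$. By Lemma~\ref{lem:thin}(i), $\varphi$ kills commutators in $\mathfrak a$. By Lemma~\ref{lem:thin}(ii), $\mathfrak a$ contains the thin parts of all $z_v$. It is also stable under $\sigma$.

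The normal form was built from the $z_v$ using brackets, $\sigma$ and $(\sigma-1)^{-1}$. Each coefficient of $\tau$ in the final value involves only finitely many test functions at each stage. On these, $(\sigma-1)^{-1}$ agrees with a polynomial in $\sigma$. So we may compute inside $\mathfrak a$.

There the thin part of $R_{\bar v_0}$ equals the thin part of $\sum_j\zeta^jz_{(k,jf,-km)}$, up to commutators and the image of $\sT-1$. By Lemma~\ref{lem:thin}(ii) only the term with $k\mid j$ survives, and it is $\frac2kh_u^{*k}$ with $\Delta(u)=2m$. Lemma~\ref{lem:thin}(i) gives the result.
\end{proof}

\section{The case of other genera}\label{sec:other}
\begin{proof}[Proof of Theorem~\ref{thm:genera}(ii)]
One direction is Lemma~\ref{lem:bracket}. For the other, assume that $\VW^\theta$ is independent of the generic polarization for primitive classes of rank $3$.

Every even negative definite lattice $\Pi$ of rank two embeds primitively in $H^2(Y,\BZ)$ by \cite{Nik}. Take $\Pi$ with a basis which, together with $0$, forms a nearly equilateral triangle. Let $a,b,c$ be line bundle classes whose first Chern classes are the three vertices. The class $v=a+b+c$ is primitive. Let $H_0$ be a generic ample class in $\Pi^\perp$.

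The vertices are the three points of $\Pi$ nearest to the centroid, and all other points are about twice as far or farther. By \eqref{eq:disc}, $a+b+c$ is the only decomposition of $v$ into three rank one classes with $\Delta\ge0$ and equal $H_0$-slope.

Consider the wall on which $a+b$ and $c$ have equal slope. Near $H_0$ it is cut into two halves by the wall on which $a$ and $b$ have equal slope. The jump of $z_v$ across either half is a sum of brackets of a rank two class with a rank one class. Among these classes only $z_{a+b}$ differs between the two halves, and it differs by $\pm[z_a,z_b]$. Since $\varphi$ kills both jumps, $\varphi([[z_a,z_b],z_c])=0$. By \eqref{eq:ellkernel} this says
\[ \Res_y\Res_x\ \kappa(x)^{N_1}\kappa(x+y)^{N_2}\kappa(y)^{N_3}=0, \]
where $(N_1,N_2,N_3)=-(\chi(a,b),\chi(a,c),\chi(b,c))$.

These triples are Zariski dense, and each coefficient of $\tau$ is polynomial in the $N_i$. So the identity holds for all $N_i$. Let $g=-(\log\theta)''$. The terms of top degree in the $N_i$ give
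\[ \Res_y\Res_x\,g(x)^2g(x+y)g(y)^m=0\qquad(m\ge0). \]
The inner residue is $g(y)^m$ times the sum of $g'''(y)/6$ and a constant multiple of $g'(y)$. Hence $\Res g^mg'''=0$ for all $m\ge 0$. Integrating by parts twice gives $\Res g^m(g')^3=0$ for all $m\ge0$.

The even series $(g')^2$ is a Laurent series in $1/g$, and $\Res g^jg'\neq0$ only for $j=-1$. So $(g')^2$ contains no negative powers of $g$, and is a cubic polynomial in $g$. Thus $g$ is a Weierstrass $\wp$-function plus a constant, and $\theta=e^{cy^2}\sigma(y)$.
\end{proof}

\end{document}
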